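\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\le{\leqslant}\def\ge{\geqslant}
\def\eps{\varepsilon}
\def\d{\,\mathrm d}
\def\T{\mathbb T}\def\Z{\mathbb Z}
\def\M{\mathrm M}
\def\grM{\mathfrak M}\def\grm{\mathfrak m}\def\grB{\mathfrak B}
\def\cA{\mathscr A}
\def\bxi{\boldsymbol\xi}
\DeclareMathOperator{\mes}{mes}

\begin{document}
\title[Diagonal quartic forms]{Pairs of diagonal quartic forms:\\ asymptotic formulae in twenty-four variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the expected asymptotic formula for the number of integral zeros of a pair of diagonal quartic forms in $24$ or more variables, provided that each form in the pencil involves at least $13$ of them. For most pairs, $23$ variables suffice. The method also gives the asymptotic formula for sums of thirteen biquadrates.
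\end{abstract}
\maketitle

\section{Introduction}
Given non-zero vectors $(a_j,b_j)\in\Z^2$ $(1\le j\le s)$, let $\mathscr N(P)$ count the solutions $\mathbf x\in\Z^s\cap[-P,P]^s$ of the system
\begin{equation}\label{system}
a_1x_1^4+\ldots+a_sx_s^4=b_1x_1^4+\ldots+b_sx_s^4=0.
\end{equation}
The circle method predicts that $\mathscr N(P)$ is governed by local densities. Write $\Lambda_j=a_j\alpha+b_j\beta$ and $v(\gamma)=\int_{-1}^1e(\gamma t^4)\d t$, and let $M(q)$ count the solutions of \eqref{system} modulo $q$. The singular integral and the singular series are
$$\mathfrak I=\iint_{\mathbb R^2}\prod_{j=1}^sv(\Lambda_j)\d\alpha\d\beta,\qquad
\mathfrak S=\prod_p\lim_{h\to\infty}p^{(2-s)h}M(p^h).$$
Both converge in all cases considered below. We seek the formula
\begin{equation}\label{asymp}
\mathscr N(P)=\mathfrak I\mathfrak SP^{s-8}+O(P^{s-8-\delta}),
\end{equation}
for some $\delta>0$.

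A condition on the coefficients is necessary, and we describe it in the language of Br\"udern and Wooley \cite{BW}. Call the indices $i$ and $j$ \emph{equivalent} when $\Lambda_i$ and $\Lambda_j$ are proportional. The sizes $r_1\ge\ldots\ge r_\nu$ of the equivalence classes form the \emph{profile} of \eqref{system}. Then $q_0=s-r_1$ is the least number of variables present in a non-trivial linear combination of the two forms.

The method of Cook \cite{Cook}, supplied with the sharp form of Vinogradov's mean value theorem \cite{BDG,W19}, gives \eqref{asymp} when $s\ge29$ and $q_0\ge15$. The strongest results that we know of are those of Br\"udern and Wooley \cite[Theorems 1.1 and 1.2]{BW}. They require either $s\ge26$ and $q_0\ge15$, or else $s=25$, $q_0\ge16$ and $\nu\ge5$. We reduce the number of variables and weaken the rank condition at the same time.

\begin{theorem}\label{thm1}
The asymptotic formula \eqref{asymp} holds whenever $s\ge24$ and $q_0\ge13$.
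\end{theorem}

A mild restriction on the profile removes one more variable.

\begin{theorem}\label{thm2}
The asymptotic formula \eqref{asymp} holds when $s=23$ and $q_0\ge13$, provided that $r_1+r_2\le17$ and $\nu\ge4$.
\end{theorem}

One may take $\delta=1/200$ in both theorems. The second covers every system with $s=23$ and $q_0\ge15$, apart from those of profile $(8,8,7)$. The natural target is the range $s\ge22$, $q_0\ge12$, in which the non-singular Hasse principle is known \cite{BWH}. We do not reach this range, and we return to the obstacles at the end of the paper.

As explained in \cite[\S1]{BW}, the condition $q_0\ge15$ cannot be relaxed without progress on a single quartic equation. Our main work is therefore with the Weyl sum
$$f(\alpha)=\sum_{|x|\le P}e(\alpha x^4)$$
on $\T=\mathbb R/\Z$. Let $\grM(Y)$ be the set of $\alpha\in\T$ such that $\|q\alpha\|\le YP^{-4}$ for some natural number $q\le Y$. Put $\grM=\grM(P^{1/2})$ and $\grm=\T\setminus\grM$.

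\begin{theorem}\label{thm3}
One has
$$\int_\T|f(\alpha)|^9\d\alpha\ll P^{23/4+\eps}\qquad\text{and}\qquad
\int_\grm|f(\alpha)|^{20}\d\alpha\ll P^{29/2+\eps}.$$
\end{theorem}

The exponents previously available were $35/6$ and $15$ (see \cite[Lemmata 5.2 and 5.3]{BW}). By H\"older's inequality, Theorem \ref{thm3} implies that
\begin{equation}\label{minor}
\int_\grm|f(\alpha)|^u\d\alpha\ll P^{u-4-\sigma(u)+\eps}\quad(u\ge9),\qquad
\sigma(u)=\min\Big\{\frac{9u-114}{44},\frac32\Big\}.
\end{equation}
The saving is positive for $u>38/3$, where formerly one needed $u>14$. In Waring's problem this lowers from $15$ to $13$ the number of biquadrates required for the asymptotic formula.

\begin{theorem}\label{thm4}
Let $s\ge13$. Then, for some $\delta>0$, the number of representations of $n$ as the sum of $s$ positive biquadrates is
$$\frac{\Gamma(5/4)^s}{\Gamma(s/4)}\mathfrak S_s(n)n^{s/4-1}+O(n^{s/4-1-\delta}),$$
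where $\mathfrak S_s(n)$ is the usual singular series.
\end{theorem}

We now outline the argument. The earlier bound for the twentieth moment comes from a method of Wooley \cite{W12}, in which translations $x=y+z$ turn one large value of $f$ into many large values of the sum underlying Vinogradov's mean value. We substitute $x=y+dz$ instead, with $d$ of size $P^{1/2}$. Shifts by products are familiar from the methods of Vinogradov and Burgess; see Kerr \cite{Kerr} for an application to incomplete Gauss sums. Here the difficulty is to show that different triples $(\alpha,d,y)$ seldom produce nearly the same polynomial in $z$. Two observations achieve this. First, multiplication by a typical $d$ is almost injective on any sparse subset of $\T$. This follows from the large sieve, in the spirit of the orthogonality criterion of Daboussi and K\'atai. Second, if $d$ is assembled from small primes, then a certain lattice attached to $\alpha$ and $d$ usually has no short vector. This is an elementary relative of the non-divergence arguments of Margulis. Large values on the fibres of a multiplication map also feature in the recent work of Chow and Dietmann \cite{CD} on smooth Weyl sums, where they are controlled by a Gram matrix.

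The twentieth moment is treated in \S3. In \S4 we use the first observation twice more to bound the ninth moment. The two-dimensional mean values of \S5 are variants of those in \cite{BWBull,BWJ,BW}, and they rest on a lemma of Kawada and Wooley \cite{KW}. The circle method is applied in \S\S6 and 7.

\emph{Notation.} We may suppose that $P$ is a large integer. Statements involving $\eps$ are asserted for every $\eps>0$. Implicit constants may depend on $\eps$, on fixed exponents, and on the coefficients of the linear forms in play. We write $e(z)=e^{2\pi iz}$, and $\|z\|$ for the distance from $z$ to $\Z$. Integrals with no specified range are over $\T$ or $\T^2$.

\section{Auxiliary estimates}
The results that we quote are usually stated for the sum over $1\le x\le P$. That sum is $(f-1)/2$, so they apply to $f$ as well. Hua's lemma \cite[Lemma 2.5]{V} gives
\begin{equation}\label{hua}
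\int|f|^4\d\alpha\ll P^{2+\eps},\qquad\int|f|^8\d\alpha\ll P^{5+\eps}.
\end{equation}
With $S(q,a)=\sum_{x=1}^qe(ax^4/q)$, one has by \cite[Theorem 4.1]{V}
\begin{equation}\label{approx}
f(a/q+\gamma P^{-4})=Pq^{-1}S(q,a)v(\gamma)+O\big(q^{1/2+\eps}(1+|\gamma|)^{1/2}\big).
\end{equation}
Moreover $v(\gamma)\ll(1+|\gamma|)^{-1/4}$, and $S(q,a)\ll q^{3/4}$ when $(a,q)=1$ (see \cite[Theorems 7.3 and 4.2]{V}). For $Y\ge1/2$ it follows that
\begin{equation}\label{shell}
\mes\grM(2Y)\ll Y^2P^{-4},\qquad f(\alpha)\ll PY^{-1/4}+Y^{1/2+\eps}\quad(\alpha\in\grM(2Y)\setminus\grM(Y)).
\end{equation}

Our first lemma concerns dilates. Let $1\le H\le N$, and let $\cA\subset\T$ be a $1/N$-separated set of $R$ points. For $\alpha\in\cA$ and $1\le h\le H$, define the multiplicity
$$\kappa(\alpha,h)=\#\{\alpha'\in\cA:\|h(\alpha-\alpha')\|\le H/N\}.$$
It is immediate that for each $h$, and each arc $I$ of length at most $H/N$, one has
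\begin{equation}\label{arc}
\sum_{\alpha\in\cA,\ h\alpha\in I}\kappa(\alpha,h)^{-1}\le1.
\end{equation}

\begin{lemma}\label{dilate}
If $R\ll N/H$, then $\displaystyle\sum_{h\le H}\sum_{\alpha\in\cA}\kappa(\alpha,h)\ll N^\eps HR$.
\end{lemma}

\begin{proof}
Put $J=\lceil N/(4H)\rceil$ and $A(n)=\sum_{\alpha\in\cA}e(n\alpha)$. When $\|\theta\|\le H/N$ one has $|\sum_{m=1}^Je(m\theta)|\gg J$. The sum in question is therefore
$$\ll J^{-1}\sum_{h\le H}\sum_{|m|<J}|A(hm)|^2\ll J^{-1}HR^2+J^{-1}N^\eps\sum_{1\le n\le N}|A(n)|^2,$$
by the divisor bound. The large sieve inequality shows that the last sum is $O(NR)$. Since $J\gg N/H$, the lemma follows.
\end{proof}

Separated sets will arise in the following way.

\begin{lemma}\label{discrete}
Let $E\subset\T$ be a set with $\mes E\ll P^{\eps-1}$. Then $E$ contains a $P^{-4}$-separated set of $R$ points, where $P^{4-\eps}\mes E\ll R\le P^3$.
\end{lemma}

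\begin{proof}
A maximal $P^{-4}$-separated subset of $E$ has at least $\frac12P^4\mes E$ points. If it has more than $P^3$, retain $P^3$ of them.
\end{proof}

By \eqref{hua}, this applies to every measurable set on which $|f|\ge P^{3/4}$.

We also need discrete versions of two known mean values. Put $X=\lceil P^{1/2}\rceil$ and
$$V(\bxi)=\max_I\Big|\sum_{z\in I}e(4\xi_1z+6\xi_2z^2+4\xi_3z^3+\xi_4z^4)\Big|,\qquad
G(a,b)=\max_J\Big|\sum_{z\in J}e(az^3+bz)\Big|.$$
Here $I$ runs over the intervals of integers in $[1,X]$, and $J$ over the integral progressions of common difference $2$ in $[-2P,2P]$.

\begin{lemma}\label{boxes}
Partition $\T^4$ into boxes $\grB$ with sides $(10X^j)^{-1}$ $(1\le j\le4)$, and $\T^2$ into boxes $\grB'$ with sides $P^{-3}$ and $P^{-1}$. Then
$$\sum_\grB\sup_\grB V^{20}\ll X^{20+\eps}\qquad\text{and}\qquad\sum_{\grB'}\sup_{\grB'}G^6\ll P^{7+\eps}.$$
\end{lemma}

\begin{proof}
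By partial summation, the supremum of $V$ or $G$ on a box is at most a constant multiple of its infimum there. So it suffices to prove that $\int_{\T^4}V^{20}\ll X^{10+\eps}$ and $\iint G^6\ll P^{3+\eps}$. We detect membership of $I$ or $J$ by a Fourier integral, and absorb the new frequency in the linear coefficient. This replaces each maximum by the sum over the full range, at the cost of a power of $\log P$.

The first bound is now Vinogradov's mean value theorem in degree four \cite{BDG,W19}. For the second, we count the solutions of $\sum_{i=1}^3(z_i^j-w_i^j)=0$ $(j=1,3)$ with $|z_i|,|w_i|\le2P$. These satisfy
$$(z_1+z_2)(z_2+z_3)(z_3+z_1)=(w_1+w_2)(w_2+w_3)(w_3+w_1).$$
If both sides vanish, the linear equation leaves $O(P^3)$ solutions. Otherwise there are $O(P^\eps)$ choices of $\mathbf w$ for each $\mathbf z$.
\end{proof}

\section{The twentieth moment}
Fix a natural number $n$, on which implicit constants in this section may depend, and put $L=\frac12X^{1/n}$. Let $\mathscr D$ be the set of products of $n$ primes from $(L,2L]$. Then $\#\mathscr D\gg X^{1-\eps}$, and $2^{-n}X<d\le X$ for all $d\in\mathscr D$. For $\alpha\in\T$ and $d\in\mathbb N$, consider the lattice
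$$\Gamma_d=\{(m,P^4(m\alpha-b)):m,b\in\Z,\ d^2\mid m\},$$
which has determinant $d^2P^4$. Let $\lambda(d)$ be the least supremum norm of a non-zero vector in $\Gamma_d$. We say that $d\in\mathscr D$ is \emph{good} for $\alpha$ if $\lambda(d)\ge dP^2/(4L)$.

\begin{lemma}\label{good}
If $\alpha\notin\grM(P^{3/2})$, then at least half of the elements of $\mathscr D$ are good for $\alpha$.
\end{lemma}

\begin{proof}
Write $\rho(d)=\lambda(d)/(dP^2)$. Minkowski's theorem gives $\rho(d)\le1$, and the hypothesis gives $\rho(1)\ge P^{-1/2}$. Let $d\le X$, and fix a shortest non-zero vector $\mathbf u\in\Gamma_d$. Since $\lambda(d)\le dP^2<P^4$, its first coordinate is $d^2q$, with $1\le|q|\le P^2$.

Let $p\in(L,2L]$ be a prime not dividing $q$. This condition excludes only $O(1)$ primes. A non-zero vector $\mathbf u'\in\Gamma_{dp}$ lies in $\Gamma_d$. If it is parallel to $\mathbf u$, then it is an integral multiple of $\mathbf u$, and hence of $p^2\mathbf u$. If not, then $2|\mathbf u||\mathbf u'|\ge d^2P^4$. Consequently
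$$\rho(dp)\ge\min\Big\{p\rho(d),\frac1{2p\rho(d)}\Big\}\ge\min\Big\{p\rho(d),\frac1{4L}\Big\}.$$

Starting from $d=1$, choose $p_1,\ldots,p_n$ in turn, avoiding the excluded primes at each step. The product $d$ satisfies $\rho(d)\ge\min\{dP^{-1/2},1/(4L)\}=1/(4L)$, and so is good. The proportion of $n$-tuples of primes omitted is $o(1)$, and each element of $\mathscr D$ arises from at most $n!$ tuples. The lemma follows.
\end{proof}

The next lemma removes unwanted factors from rational approximations.

\begin{lemma}\label{gcd}
Let $d\in\mathbb N$, $y\in\Z$ and $g=(d,y)$. If $|y|\|d\theta\|+d\|y\theta\|<1$, then $\|g\theta\|\le(g/d)\|d\theta\|$.
\end{lemma}

\begin{proof}
Let $a$ and $b$ be integers nearest to $d\theta$ and $y\theta$. Then $|ay-bd|<1$, so that $ay=bd$ and $d/g$ divides $a$. Finally $|g\theta-ag/d|=(g/d)\|d\theta\|$.
\end{proof}

Now let $\cA\subset\T\setminus\grM(P^{3/2})$ be a $P^{-4}$-separated set of $R\le P^3$ points, and define $\kappa$ with $N=P^4$ and $H=X$. Call a triple $(\alpha,d,y)$ \emph{admissible} if $\alpha\in\cA$, if $d$ is good for $\alpha$, and if $y$ is an integer with $|y|\le2X^2$. Attach to it the point $\bxi=\bxi(\alpha,d,y)\in\T^4$ with coordinates
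$$\xi_j=\alpha d^jy^{4-j}\qquad(1\le j\le4).$$
The following spacing estimate is the key to this section.

\begin{lemma}\label{spacing}
For each box $\grB$ of Lemma \ref{boxes}, one has
$$\sum(d,y)^{-6}\kappa(\alpha,d)^{-1}\ll L^2,$$
where the sum is over the admissible triples with $\bxi(\alpha,d,y)\in\grB$.
\end{lemma}

\begin{proof}
We first fix $d$ and $y$, and write $g=(d,y)$. Let $\beta$ be the difference of two values of $\alpha$ that occur with this pair. We claim that for $0\le i\le3$ one has
$$\|\beta g^id^jy^{4-i-j}\|\le\tfrac1{10}(g/d)^iX^{-i-j}\qquad(1\le j\le4-i).$$
For $i=0$ this holds because both points lie in $\grB$. Suppose that it holds for some $i\le2$, and put $\theta=\beta g^id^jy^{3-i-j}$ with $1\le j\le3-i$. Then $|y|\|d\theta\|+d\|y\theta\|\le3/10$, and Lemma \ref{gcd} gives the claim for $i+1$. The case $i=3$ shows that $\|g^3d\beta\|\ll g^3X^{-7}$. Since $XP^{-4}\ge X^{-7}$, the points $d\alpha$ lie in $O(g^3)$ arcs of length $XP^{-4}$. By \eqref{arc}, the pair $d,y$ therefore contributes $O(g^{-3})$ to the sum.

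Next, choose a triple $(\alpha,d,y)$ in the sum for which $g=(d,y)$ is least. It suffices to show that only $O(g^3L^2)$ pairs $d',y'$ occur. Let $(\alpha',d',y')$ be any triple in the sum, with attached point $\bxi'$, and put $D=dy'-d'y$. For $j=2,3$ we have
$$y'\xi'_{j+1}-d'\xi'_j=0,\qquad y'\xi_{j+1}-d'\xi_j=\alpha d^jy^{3-j}D.$$
On subtracting, we find that
$$\|\alpha d^3D\|\le\tfrac3{10}X^{-2},\qquad\|\alpha d^2yD\|\le\tfrac3{10}X^{-1}.$$
Thus Lemma \ref{gcd} applies with $\theta=\alpha d^2D$, and gives $\|\alpha gd^2D\|\ll gX^{-3}$. Also $|D|\le4X^3$. Hence $gd^2D$ is the first coordinate of a vector in $\Gamma_d$ of norm $O(gX^5)$. As $d$ is good, we have $\lambda(d)\gg X^5/L$, and so there are $O(g^2L^2)$ possible values of $D$. Each of them determines $d'$ modulo $d/g$, which leaves $O(g)$ choices for $d'$. Then $y'$ is determined, and the proof is complete.
\end{proof}

\begin{proof}[The proof of the second estimate in Theorem \ref{thm3}]
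Let $d\in\mathscr D$. Substitute $x=y+dz$ in $f(\alpha)$, and sum over $1\le z\le X$. For fixed $y$, the condition $|y+dz|\le P$ confines $z$ to an interval, and so
$$X|f(\alpha)|\le\sum_{|y|\le2X^2}V(\bxi(\alpha,d,y)).$$
Since $\sum_{|y|\le2X^2}(d,y)\ll X^{2+\eps}$, H\"older's inequality yields
$$|f(\alpha)|^{20}\ll X^{18+\eps}\sum_{|y|\le2X^2}(d,y)^{-6}V(\bxi(\alpha,d,y))^{20}.$$
Divide by $\kappa(\alpha,d)$, and sum over $\alpha\in\cA$ and over the $d$ that are good for $\alpha$. Lemmata \ref{spacing} and \ref{boxes} give
$$\sum_{\alpha,d}\kappa(\alpha,d)^{-1}|f(\alpha)|^{20}\ll X^{38+\eps}L^2.$$
By Lemma \ref{good}, there are $\gg RX^{1-\eps}$ terms on the left. Cauchy's inequality and Lemma \ref{dilate} then show that $\sum_{\alpha,d}\kappa(\alpha,d)^{-1}\gg RX^{1-\eps}$. If $|f|\ge T$ on $\cA$, we conclude that $RT^{20}\ll X^{37+2/n+\eps}$. As $n$ is arbitrary, this means that $RT^{20}\ll P^{37/2+\eps}$. By Lemma \ref{discrete},
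$$\mes\{\alpha\notin\grM(P^{3/2}):|f(\alpha)|\ge T\}\ll P^{29/2+\eps}T^{-20}\qquad(T\ge P^{3/4}).$$

We sum this over dyadic values of $T$. The points with $|f|<P^{3/4}$ contribute $O(P^{14+\eps})$ to the twentieth moment, by \eqref{hua}. Finally, \eqref{shell} shows that for $P^{1/2}\le Y\le P^{3/2}$ the set $\grM(2Y)\setminus\grM(Y)$ contributes
$$\ll P^{16}Y^{-3}+P^{-4}Y^{12+\eps}\ll P^{29/2}.$$
A dyadic summation over $Y$ completes the proof.
\end{proof}

\section{The ninth moment}
Differencing $f$ once produces cubic sums whose coefficients lie on the lines $b=ah^2$ in $\T^2$. We begin by showing that these lines seldom cluster. Let $\mathscr G=(P^{-3}\Z/\Z)\times(P^{-1}\Z/\Z)$, and for $(a,b)\in\mathscr G$ put
$$\mathscr H(a,b)=\{1\le h\le2P:\|ah^2-b\|\le5/P\}.$$

\begin{lemma}\label{cluster}
One has $\displaystyle\sum_{(a,b)\in\mathscr G}\big(\#\mathscr H(a,b)\big)^4\ll P^{4+\eps}$.
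\end{lemma}

\begin{proof}
Let $k$ be a power of $2$ with $8\le k\le2P$, and let $\mathscr G_k$ consist of the points with $k\le\#\mathscr H(a,b)<2k$. It is enough to prove that $\#\mathscr G_k\ll P^{4+\eps}k^{-4}$. Let $\cA_h$ be the set of $a$ such that $h\in\mathscr H(a,b)$ for some $b$ with $(a,b)\in\mathscr G_k$. Plainly $\sum_h\#\cA_h\le2k\#\mathscr G_k$.

If $a\in\cA_h$ and $a\le\theta<a+P^{-3}$, then $\|\theta(h'^2-h^2)\|\le14/P$ for at least $k-1$ integers $h'\ne h$ in $[1,2P]$. Integrating over $\theta$, we see that $\#\cA_h\ll P^3/k$. Hence Lemma \ref{dilate} applies to $\cA_h$, with $N=P^3$ and $H=k$. Writing $\kappa_h$ for the associated multiplicity, we obtain
\begin{equation}\label{kap}
\sum_h\sum_{d\le k}\sum_{a\in\cA_h}\kappa_h(a,d)\ll P^\eps k^2\#\mathscr G_k.
\end{equation}

For $k/8<d\le k/4$, let $\mathfrak C_c(h,d)$ be the set of $\theta\in\T$ for which there are distinct non-zero integers $t_1,t_2$ with
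$$1\le h+dt_i\le2P,\qquad\|\theta w_i\|\le c/P,\qquad\text{where }w_i=t_i(2h+dt_i).$$
Call $(a,h,d)$ \emph{marked} if $a\in\cA_h$ and $da\in\mathfrak C_{10}(h,d)$. When $(a,b)\in\mathscr G_k$, all but at most $2d\le k/2$ elements $h$ of $\mathscr H(a,b)$ are congruent modulo $d$ to two further elements. Since $dw_i=(h+dt_i)^2-h^2$, each such $h$ gives a marked triple. Given $a$ and $h$, there are at most $11$ values of $b$ with $h\in\mathscr H(a,b)$. So there are $\gg k^2\#\mathscr G_k$ marked triples, and Cauchy's inequality combines with \eqref{kap} to give
$$k^2\#\mathscr G_k\ll P^\eps\sum_{(a,h,d)\text{ marked}}\kappa_h(a,d)^{-1}.$$
We have $|w_i|\le32P^2/k$. Thus, for a marked triple, the arc of length $kP^{-3}$ centred at $da$ lies in $\mathfrak C_{42}(h,d)$. On integrating \eqref{arc} as the centre of $I$ runs over this set, we deduce that
\begin{equation}\label{marked}
k^2\#\mathscr G_k\ll P^{3+\eps}k^{-1}\sum_{h,d}\mes\mathfrak C_{42}(h,d).
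\end{equation}

When $\theta w_1$ is fixed modulo $1$, the possible values of $\theta w_2$ are evenly distributed over a coset of the subgroup of $\T$ of order $|w_1|/(w_1,w_2)$. A given pair $t_1,t_2$ therefore contributes
$$\ll P^{-2}+P^{-1}(w_1,w_2)/|w_1|$$
to the measure of $\mathfrak C_{42}(h,d)$. Put $m=2h+dt_1$, so that $1\le m\le4P$. Then $w_1=t_1m$ and $w_2\equiv dt_2(t_2-t_1)\pmod m$, whence
$$(w_1,w_2)/|w_1|\le(m,dt_2(t_2-t_1))/m.$$
For fixed $d,t_1,t_2$, the sum of the right hand side over $h$ is $O(P^\eps)$. There are $O(P^2/k)$ choices for $d,t_1,t_2$. Hence the sum in \eqref{marked} is $O(P^{1+\eps}/k)$, and $\#\mathscr G_k\ll P^{4+\eps}k^{-4}$, as required.
\end{proof}

\begin{proof}[The proof of the first estimate in Theorem \ref{thm3}]
It is convenient to work with $f(2\alpha)$, which has the same distribution as $f(\alpha)$. With $z=2x+h$ one has $2((x+h)^4-x^4)=hz^3+h^3z$, and so
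$$|f(2\alpha)|^2\le2P+1+2\sum_{1\le h\le2P}G(\alpha h,\alpha h^3).$$
Suppose that $|f(2\alpha)|\ge T\ge P^{3/4}$ on a $P^{-4}$-separated set $\cA$ of $R\le P^3$ points. Define $\kappa$ with $N=P^4$ and $H=2P$.

Let $(a,b)\in\mathscr G$. If $(\alpha h,\alpha h^3)$ lies in the box $[a,a+P^{-3})\times[b,b+P^{-1})$, then $h\in\mathscr H(a,b)$. By \eqref{arc}, the sum of $\kappa(\alpha,h)^{-1}$ over all such pairs $\alpha,h$ is at most $\#\mathscr H(a,b)$. H\"older's inequality, with Lemmata \ref{cluster} and \ref{boxes}, now gives
$$\sum_{\alpha,h}\kappa(\alpha,h)^{-1}G(\alpha h,\alpha h^3)^{9/2}\ll P^\eps(P^4)^{1/4}(P^7)^{3/4}=P^{25/4+\eps}.$$
Since $\kappa^{2/7}\le\kappa$, a second application of H\"older's inequality, with Lemma \ref{dilate}, shows that
$$RT^2\ll\sum_{\alpha,h}G(\alpha h,\alpha h^3)\ll P^\eps(P^{25/4})^{2/9}(RP)^{7/9}.$$
Thus $RT^9\ll P^{39/4+\eps}$. By Lemma \ref{discrete}, the set where $|f|\ge T$ has measure $O(P^{23/4+\eps}T^{-9})$, and we sum over dyadic values of $T$. The points with $|f|<P^{3/4}$ contribute $O(P^{23/4+\eps})$, by \eqref{hua}.
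\end{proof}

\begin{proof}[The proof of Theorem \ref{thm4}]
Take $P=\lfloor n^{1/4}\rfloor$. By \cite[Theorem 4.4]{V}, the arcs $|q\alpha-a|\le P/(8n)$ with $q\le P/8$ contribute the stated main term, with an acceptable error. Their complement lies in $\grm$, and there we apply \eqref{minor}, noting that $\sigma(s)\ge\sigma(13)=3/44$.
\end{proof}

\section{Entangled mean values}
Throughout this section, $\M_1,\M_2,\ldots$ are pairwise independent integral linear forms in $\alpha$ and $\beta$, and $F$ is a measurable function on $\T$ with $0\le F\le|f|$. Any two of the forms define a measure-preserving map of $\T^2$ onto itself. There are non-zero integers $l_1,l_2,l_3$, with no common factor, such that $l_1\M_1+l_2\M_2+l_3\M_3=0$. For bounded measurable functions $\Phi_i$ on $\T$, one then has
\begin{equation}\label{orth}
\iint\prod_{i=1}^3\Phi_i(\M_i)\d\alpha\d\beta=\sum_{m\in\Z}\prod_{i=1}^3\widehat\Phi_i(l_im).
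\end{equation}
This is clear for trigonometric polynomials. The general case follows on passing to Fej\'er means, since the series converges absolutely by Parseval's identity.

Let $\Phi^*(Z)$ be the $Z$th largest of the numbers $|\widehat\Phi(n)|$. Then
\begin{equation}\label{dual}
Z\Phi^*(Z)\le\int|\Phi K|\d\alpha,
\end{equation}
where $K$ is a suitable trigonometric polynomial with $Z$ terms and unimodular coefficients. Every such polynomial satisfies
\begin{equation}\label{KW}
\int|K|^2|f|^2\d\alpha\ll PZ+P^{1/2+\eps}Z^{3/2},\qquad
\int|K|^2|f|^4\d\alpha\ll P^3Z+P^{2+\eps}Z^{3/2}.
\end{equation}
When all coefficients are $1$, this is \cite[Lemma 6.1]{KW}, in the form recorded in \cite[Lemma 5.4]{BW}. The general case follows because $|f|^2$ and $|f|^4$ have non-negative Fourier coefficients.

\begin{lemma}\label{uu2}
When $u>2$, one has
$$\iint F(\M_1)^uF(\M_2)^u|f(\M_3)|^2\d\alpha\d\beta\ll P\Big(\int F^u\d\alpha\Big)^2+P^{3+\eps}\int F^{2u-4}\d\alpha.$$
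\end{lemma}

\begin{proof}
Put $\Phi=F^u$. The function $|f|^2$ has at most $9P^2$ non-zero Fourier coefficients. The constant one is $O(P)$, and the others are $O(P^\eps)$ by the divisor bound. By \eqref{orth}, the integral is therefore
$$\ll P\widehat\Phi(0)^2+P^\eps\sum_{Z\le9P^2}\Phi^*(Z)^2.$$
For $Z\le9P^2$, it follows from \eqref{dual}, Schwarz's inequality and \eqref{KW} that
$$Z^2\Phi^*(Z)^2\le\int F^{2u-4}\d\alpha\int|K|^2|f|^4\d\alpha\ll P^{3+\eps}Z\int F^{2u-4}\d\alpha.$$
Divide by $Z^2$ and sum over $Z$.
\end{proof}

The next lemma recasts the cubic moment argument of \cite{BWJ} and \cite[\S5]{BW}, so that any one-dimensional moment estimate may be inserted.

\begin{lemma}\label{cubic}
When $u_1,u_2,u_3>4/3$, one has
$$\iint\prod_{i=1}^3F(\M_i)^{u_i}\d\alpha\d\beta\ll P^{2+\eps}\prod_{i=1}^3\Big(1+\int F^{2u_i-8/3}\d\alpha\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
Let $0<T\le2P+1$, let $\Phi_T$ be the indicator function of the set where $T\le F<2T$, and let $\mu_T$ be the measure of this set. By \eqref{dual} and Schwarz's inequality,
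$$\Phi_T^*(Z)^2\le\mu_T\omega/Z,\qquad\text{where }\omega=Z^{-1}\int\Phi_T|K|^2\d\alpha.$$
Trivially $\omega\le\min\{1,Z\mu_T\}$, and \eqref{hua} gives $\mu_T\ll P^{2+\eps}T^{-4}$. Together with \eqref{KW}, this supplies the bounds
\begin{align*}
\omega&\ll P^{1+\eps}T^{-2},&\omega&\ll P^{2+\eps}ZT^{-4}&&(Z\le P),\\
\omega&\ll P^{1/2+\eps}Z^{1/2}T^{-2},&\omega&\ll P^{3+\eps}T^{-4}&&(P<Z\le P^2),\\
\omega&\ll P^{2+\eps}Z^{1/2}T^{-4},&\omega&\le1&&(Z>P^2).
\end{align*}
In each row, multiply the square of the first bound by the second. This gives $\omega^3\ll P^{4+\eps}ZT^{-8}$ in all cases. We use this estimate for $Z\le P^4$, and $\omega\le1$ for larger $Z$, and find that
$$\sum_{n\in\Z}|\widehat\Phi_T(n)|^3\ll P^{2+\eps}T^{-4}\mu_T^{3/2}.$$

Now $F^u\le\sum_T(2T)^u\Phi_T$, where $T$ runs over the numbers $2^j\le2P+1$ with $j\in\Z$. By \eqref{orth} and H\"older's inequality, the integral in the lemma is
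$$\ll P^{2+\eps}\prod_{i=1}^3\sum_TT^{u_i-4/3}\mu_T^{1/2}.$$
In the $i$th sum, the terms with $T<1$ contribute $O(1)$. Each of the remaining $O(\log P)$ terms is at most $(\int F^{2u_i-8/3}\d\alpha)^{1/2}$.
\end{proof}

Our last mean value is an analogue of \cite[Theorem 7.2]{BW}, with four linear forms in place of five.

\begin{lemma}\label{four}
One has
$$\iint|f(\M_1)^6f(\M_2)^6f(\M_3)^4f(\M_4)^2|\d\alpha\d\beta\ll P^{11+\eps}.$$
\end{lemma}

\begin{proof}
Differencing twice, as in \cite[Lemma 2.3]{V}, gives $|f(\gamma)|^4\ll P\sum_nc_ne(n\gamma)$. Here the sum is finite, the $c_n$ are non-negative, $c_0\ll P^2$, and $c_n\ll P^\eps$ for $n\ne0$. The integrals
$$W(n)=\iint|f(\M_1)^6f(\M_2)^6f(\M_4)^2|e(n\M_3)\d\alpha\d\beta$$
count solutions of pairs of equations, and so are non-negative. The mean value in the lemma is thus $\ll P^3W(0)+P^{1+\eps}\sum_nW(n)$.

By \eqref{hua} one has $\int|f|^6\d\alpha\ll P^{7/2+\eps}$, and Lemma \ref{uu2} gives $W(0)\ll P^{8+\eps}$. Next, let $\Delta_i\ne0$ be the determinant of $\M_i$ and $\M_3$. Eliminating $n$ from the underlying equations, we obtain
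$$\sum_nW(n)\le\int|f(\Delta_1\theta)^6f(\Delta_2\theta)^6f(\Delta_4\theta)^2|\d\theta\le\int|f|^{14}\d\theta\ll P^{10+\eps},$$
where the last step uses \eqref{minor} and \eqref{shell}. The lemma follows.
\end{proof}

\section{The circle method}
Suppose from now on that $s\ge23$ and $q_0\ge13$. We have
$$\mathscr N(P)=\iint\mathscr F\d\alpha\d\beta,\qquad\text{where }\mathscr F=f(\Lambda_1)\cdots f(\Lambda_s).$$
To reduce to extremal profiles we use a pointwise form of \cite[Lemma 2.3]{BW}.

\begin{lemma}\label{major}
Let $k\le\nu$, and let $u_1,\ldots,u_k$ be positive numbers with sum $s$, satisfying $r_1+\ldots+r_l\le u_1+\ldots+u_l$ for $1\le l\le k$. Given $z_1,\ldots,z_s\ge0$, there are pairwise inequivalent indices $j_1,\ldots,j_k$ with $z_1\cdots z_s\le z_{j_1}^{u_1}\cdots z_{j_k}^{u_k}$.
\end{lemma}

\begin{proof}
We may suppose that all $z_j$ are positive. Let $w_1\ge\ldots\ge w_\nu$ be the maxima of $z_j$ on the equivalence classes, and put $u_l=0$ for $l>k$. By rearrangement, $z_1\cdots z_s\le\prod_lw_l^{r_l}$. Moreover
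\[\prod_{l\le\nu}w_l^{u_l-r_l}=\prod_{l<\nu}(w_l/w_{l+1})^{(u_1-r_1)+\ldots+(u_l-r_l)}\ge1.\qedhere\]
\end{proof}

In particular, the choice $\mathbf u=(s-11,11)$ shows that when $0\le z_j\ll1$, one has
\begin{equation}\label{two}
z_1\cdots z_s\ll\sum_{i,j\text{ inequivalent}}(z_iz_j)^{11}.
\end{equation}

Put $Q=P^{1/8}$. Let $\mathfrak V\subset\T^2$ be the union of the disjoint squares
$$\|\alpha-a/q\|\le QP^{-4},\qquad\|\beta-b/q\|\le QP^{-4},$$
with $1\le a,b\le q\le Q$ and $(q,a,b)=1$. Let $\mathfrak W$ be the union of $\mathfrak V$ and the set on which $\Lambda_i,\Lambda_j\in\grM$ for some inequivalent indices $i,j$. The minor arcs are $\mathfrak w=\T^2\setminus\mathfrak W$.

\begin{lemma}\label{mainterm}
Both $\mathfrak I$ and $\mathfrak S$ converge absolutely, and
$$\iint_{\mathfrak W}\mathscr F\d\alpha\d\beta=\mathfrak I\mathfrak SP^{s-8}+O(P^{s-8-3/80}).$$
\end{lemma}

\begin{proof}
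Write $\mathscr S(q,a,b)=\prod_jq^{-1}S(q,\Lambda_j(a,b))$. For inequivalent $i,j$, the map $(\Lambda_i,\Lambda_j)$ is an endomorphism of $\T^2$ with finite kernel. If $(q,a,b)=1$, and the coordinates of the image of $(a/q,b/q)$ have reduced denominators $q_1,q_2$, then $q\ll q_1q_2$. Hence \eqref{two} gives
$$\sum_{q>Q}\sum_{\substack{1\le a,b\le q\\(q,a,b)=1}}|\mathscr S(q,a,b)|\ll\sum_{q_1q_2\gg Q}(q_1q_2)^{-7/4}\ll Q^{-1/2}.$$
The complete series is thus absolutely convergent. By multiplicativity and orthogonality, its sum is $\mathfrak S$. Similarly, \eqref{two} and the bound for $v$ show that the integral $\mathfrak I$ converges absolutely, and that the part outside $[-Q,Q]^2$ is $O(Q^{-7/4})$. Since $\mes\mathfrak V\ll Q^5P^{-8}$, we infer from \eqref{approx} that
$$\iint_{\mathfrak V}\mathscr F\d\alpha\d\beta=\mathfrak I\mathfrak SP^{s-8}+O(P^{s-8}Q^{-1/2}+P^{s-9}Q^{6+\eps}).$$

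Suppose next that $\Lambda_i,\Lambda_j\in\grM(Y)$, with $i,j$ inequivalent. Solving for $\alpha$ and $\beta$, we find a natural number $q\ll Y^2$ with $\|q\alpha\|+\|q\beta\|\ll Y^2P^{-4}$. It follows that on $\mathfrak W\setminus\mathfrak V$ every $\Lambda_l$ lies in $\grM(CP)$, for a suitable constant $C$, while no two inequivalent forms both lie in $\grM(P^{1/20})$. By \eqref{two} and \eqref{shell},
\[\iint_{\mathfrak W\setminus\mathfrak V}|\mathscr F|\d\alpha\d\beta\ll P^{s-22}\int_{\grM(CP)}|f|^{11}\d\alpha\int_{\grM(CP)\setminus\grM(P^{1/20})}|f|^{11}\d\alpha\ll P^{s-8-3/80}.\qedhere\]
\end{proof}

\section{The proofs of Theorems \ref{thm1} and \ref{thm2}}
Only three minor arc integrals need to be estimated.

\begin{lemma}\label{minorarcs}
Let $\mathbf u=(u_1,\ldots,u_k)$ be one of the tuples
$$(13,13),\qquad(11,11,2),\qquad(10,7,\tfrac{11}2,\tfrac12),$$
and let $U$ be the sum of its entries. If $\M_1,\ldots,\M_k$ are pairwise independent forms chosen from the $\Lambda_j$, then
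$$\iint_{\mathfrak w}\prod_{i=1}^k|f(\M_i)|^{u_i}\d\alpha\d\beta\ll P^{U-8-1/176+\eps}.$$
\end{lemma}

\begin{proof}
Put $F=|f|\mathbf 1_\grm$. At each point of $\mathfrak w$, at most one of the $\M_i$ lies in $\grM$. Consider first the part where $\M_i\in\grM$. The product of the other factors is there at most $\sum_{l\ne i}F(\M_l)^{U-u_i}$. By \eqref{shell} and \eqref{minor}, this part contributes
$$\ll\int_\grM|f|^{u_i}\d\alpha\int F^{U-u_i}\d\alpha\ll P^{U-8-\sigma(U-u_i)+\eps}(1+P^{1-u_i/8}).$$
If $u_i\ge10$, then $\sigma(U-u_i)=\sigma(13)=3/44$. If $u_i$ is $7$ or $11/2$, then $\sigma(U-u_i)\ge15/22$ and $1-u_i/8\le5/16$. If $u_i\le2$, then $\sigma(U-u_i)=3/2$. In every case the contribution is $O(P^{U-8-3/44+\eps})$.

It remains to treat the part where all the $\M_i$ lie in $\grm$, so that $|f|$ may be replaced by $F$. For $\mathbf u=(13,13)$, the estimate \eqref{minor} gives $O(P^{18-3/22+\eps})$. For $\mathbf u=(11,11,2)$, Lemma \ref{uu2} gives the bound
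$$P^{15-2\sigma(11)+\eps}+P^{17-\sigma(18)+\eps}\ll P^{16-1/11+\eps}.$$
For the third tuple, observe that
$$(10,7,\tfrac{11}2,\tfrac12)=\tfrac14(6,6,4,2)+\tfrac34(\tfrac{34}3,\tfrac{22}3,6,0).$$
Lemma \ref{cubic}, together with the cases $u=20$, $12$ and $28/3$ of \eqref{minor}, shows that
$$\iint F(\M_1)^{34/3}F(\M_2)^{22/3}F(\M_3)^6\d\alpha\d\beta\ll P^{50/3-15/44+\eps}.$$
By H\"older's inequality and Lemma \ref{four}, the contribution in this case is
\[\ll P^\eps(P^{11})^{1/4}(P^{50/3-15/44})^{3/4}=P^{15-1/176+\eps}.\qedhere\]
\end{proof}

In view of Lemma \ref{mainterm}, both theorems follow once we show that
\begin{equation}\label{goal}
\iint_{\mathfrak w}|\mathscr F|\d\alpha\d\beta\ll P^{s-8-1/176+\eps}.
\end{equation}

\begin{proof}[The proof of Theorem \ref{thm1}]
Put $l=\min\{2,s-r_1-r_2\}$. Then $r_1\le s-13$ and $r_1+r_2\le s-l$. Hence Lemma \ref{major} applies with $\mathbf u=(s-13,13-l,l)$, the last entry being omitted when $l=0$. We also have $s-13\ge13-l$. For $l=2$ this is the hypothesis $s\ge24$, and for $l\le1$ it follows from $r_1\ge r_2=q_0-l$. Estimating the surplus factors trivially, we obtain
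$$\mathscr F\ll P^{s-26+l}\sum|f(\M_1)f(\M_2)|^{13-l}|f(\M_3)|^l,$$
where the sum is over the choices of pairwise independent forms from the $\Lambda_j$. When $l=0$ or $2$, Lemma \ref{minorarcs} gives \eqref{goal} at once. When $l=1$ we first apply Schwarz's inequality, since $(12,12,1)$ is the mean of $(13,13,0)$ and $(11,11,2)$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm2}]
The hypotheses give $r_1\le10$, $r_1+r_2\le17$ and $r_1+r_2+r_3\le22$. Thus Lemma \ref{major} applies with $\mathbf u=(10,7,\frac{11}2,\frac12)$, and \eqref{goal} follows from Lemma \ref{minorarcs}.
\end{proof}

We end by recording where the method stops. For the profile $(8,8,7)$, Lemma \ref{cubic} and \eqref{minor} bound the critical integral by $P^{15+\eps}$, whereas $o(P^{15})$ is needed. A power saving in either estimate of Theorem \ref{thm3} would settle this case. The condition $q_0\ge12$ is further away. Our estimates do not exclude the possibility that $|f|$ has size $P^{35/44}$ on a subset of $\grm$ of measure $P^{-31/22}$. Such a set would contribute $P^{8+3/22}$ to the twelfth moment, where the method requires $o(P^8)$.

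\end{document}
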